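\documentclass[12pt]{article}

\title{Symplectic embeddings of ellipsoids of arbitrary eccentricity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\w}{\mathbf{w}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}

\begin{document}
\maketitle

\begin{abstract}
Let $c(a,b)$ be the smallest scaling of the four-dimensional ellipsoid $E(1,b)$ into which $E(1,a)$ symplectically embeds. This function was known in full for $b=1$ and for even integers $b$, and Cristofaro-Gardiner and Kleinman showed that it begins with an infinite staircase for $b=\frac32$. We give an explicit formula for $c(a,b)$, valid for all real $a$ and $b$ with $a\ge 9$ or $b\ge 7$. It involves the volume and four families of obstructions. One of these families produces a new infinite staircase, in the variable $b$, for every integer $a\ge4$. We also show that the formula holds for all $a,b\ge1$ once the three known staircases and finitely many further obstructions are added, and we give an explicit bound on where the latter occur.
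\end{abstract}

\section{Introduction}
\subsection{Statement of results}

Write $E(a,b)=\{\pi|z_1|^2/a+\pi|z_2|^2/b\le1\}\subset\mathbb{C}^2$. Up to scaling, the question of when one such ellipsoid symplectically embeds into another is answered by the continuous function
\[
c(a,b)=\inf\{\lambda : E(1,a)\stackrel{s}{\hookrightarrow}E(\lambda,\lambda b)\},\qquad a,b\ge1 .
\]
The volume gives $c(a,b)\ge\sqrt{a/b}$. McDuff \cite{hofer} proved that $c(a,b)$ is the supremum of the ratios $c_j(E(1,a))/c_j(E(1,b))$, $j\ge1$, where the ECH capacities $c_0\le c_1\le\cdots$ of $E(1,a)$ list the numbers $x+ay$ with $x,y\in\mathbb{Z}_{\ge0}$ \cite{qech}. This is a comparison of infinitely many lattice point counts, and it has been carried out for few values of $b$.

Our starting point is the following result. For $(k,l)\in\{(1,1),(2,1),(3,2)\}$, put $r_0=r_1=1$, and let $r_{i+1}+r_{i-1}$ be $\frac{k+l+1}{k}r_i$ for even $i$ and $\frac{k+l+1}{l}r_i$ for odd $i$. Put $a_i=(k/l)^{(-1)^i}r_{i+1}^2/r_i^2$ and $b_i=r_{i+2}/r_i$. The $a_i$ increase to a limit $\phi$, which is $\frac{7+3\sqrt5}{2}$, $3+2\sqrt2$ and $2+\sqrt3$ in the three cases.

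\begin{theorem}[{\cite[Thm.~1.4]{cgk}}]\label{thm:cgk}
For these $(k,l)$ and all $i\ge0$, the function $c(a,\frac kl)$ equals $a/\sqrt{ka_i/l}$ on $[a_i,b_i]$ and $\sqrt{la_{i+1}/k}$ on $[b_i,a_{i+1}]$.
\end{theorem}

The cases $b=1$ and $b=2$ are due to McDuff--Schlenk \cite{ms} and Frenkel--M\"uller \cite{fm}, who computed these two functions for all $a$. Cristofaro-Gardiner, Frenkel and Schlenk \cite{cgfs} did the same for every even integer $b\ge4$. For other $b$, it is known that only the volume obstructs when $a$ is large \cite{bh}, and that $c(\cdot,b)$ has no infinite staircase unless $b\in\{1,\frac32,2\}$ \cite{special,cgmm}. When $a$ and $b$ are both integers, $c(a,b)$ can be read off from the packing numbers in \cite{bp}. Evans \cite[\S7.5]{evans} has recently constructed further embeddings, and he records that the general problem is open.

In this paper we let both variables range over the real numbers. Let $\cL$ consist of the constant function $1$ and four families of functions of $(a,b)$. The first three, indexed by integers $m,d\ge1$ and $j\ge0$, are
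\begin{gather*}
L_{m,j}=\frac{\min(a,m+2j+1)}{\max(b,m)+j},\\[4pt]
A_{2d-1}=\frac{d\min(a,2d+3)}{(d+1)\max(b,2d-1)},\qquad
A_{2d}=\frac{d\min(a,2d+4)+1}{(d+1)\max(b,2d)},\\[4pt]
H_{2d-1}=\frac{d\min(2a,4d+3)}{d\max(2b,4d-1)+\max(b,2d-1)},\\[4pt]
H_{2d}=\frac{d\min(2a,4d+5)+\min(a,2d+3)}{(d+1)\max(2b,4d+1)} .
\end{gather*}
For the fourth, fix an integer $N\ge4$ and define
\[
y_0=0,\qquad y_1=1,\qquad y_{i+1}=\sqrt N\,y_i-y_{i-1}.
\]
Let $u_i$ be the integer equal to $y_i$ for odd $i$ and to $y_i/\sqrt N$ for even $i$. For $i\ge1$, write $u_i+u_{i+2}=dN+\rho$ with $0\le\rho<N$, and set
\[
S_{N,i}=\frac{d\min(a,N)+\min(a,\rho)}{\max(u_ib,\,u_{i+2})}.
\]

\begin{theorem}\label{thm:main}
Let $a,b\ge1$ be real numbers with $a\ge9$ or $b\ge7$. Then
\[
c(a,b)=\max\Big(\sqrt{a/b},\ \sup_{\mu\in\cL}\mu(a,b)\Big).
\]
\end{theorem}

At any point, at most one function in $\cL$ exceeds $\sqrt{a/b}$. The functions $L_{m,j}$, $A_m$, $H_m$ and $S_{N,i}$ have their corners at the points
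\[
(m+2j+1,\,m),\qquad (m+4,\,m),\qquad (m+\tfrac52,\,m+\tfrac12),\qquad (N,\,u_{i+2}/u_i).
\]
For even $b=m$, the functions $L_{m,j}$ and $A_m$ are the linear steps and the affine step of \cite{cgfs}. The bound $9$ cannot be lowered to $8$, because the obstruction $c(8,1)=\frac{17}{6}$ of \cite{ms} does not come from $\cL$.

Theorem~\ref{thm:main} leaves out a bounded set of parameters. On that set, Theorem~\ref{thm:cgk} supplies all but finitely many of the missing obstructions. Let $\mathcal{R}$ be the set of functions $c_{f_i}(E(1,a))/c_{f_i}(E(1,b))$, where $f_i=\frac12(r_ir_{i+2}+r_i+r_{i+2}-1)$ and $(r_i)$ is one of the three sequences above.

\begin{theorem}\label{thm:all}
There is a finite set $\mathcal{F}$ of functions such that, for all real $a,b\ge1$,
\[
c(a,b)=\max\Big(\sqrt{a/b},\ \sup_{\mu\in\cL\cup\mathcal{R}\cup\mathcal{F}}\mu(a,b)\Big).
\]
Each member of $\mathcal{F}$ is the function \eqref{eqn:mu} of the unique exceptional pair that obstructs at some rational point $(a,b)$ with $b<a<9$ and with both denominators less than $1200$.
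\end{theorem}

\begin{remark}
We do not list the members of $\mathcal{F}$, so in the region $a<9$, $b<7$ our formula falls short of being fully explicit. The set $\mathcal{F}$ includes the isolated steps found in \cite{ms} and \cite{fm}.
\end{remark}

Although only three targets have an infinite staircase, the family $S_{N,i}$ shows that infinitely many domains have one. Let $\beta_N\ge1$ solve $\beta+\beta^{-1}=N-2$. The numbers $y_{i+1}^2/y_i^2$ decrease from $N$ to $\beta_N$.

\begin{corollary}\label{cor:stairs}
For all integers $N\ge4$ and $i\ge1$,
\[
c(N,b)=\begin{cases}
\sqrt N\,y_{i+1}/y_{i+2} & \text{if } b\in[\,y_{i+2}^2/y_{i+1}^2,\ y_{i+2}/y_i\,],\\[2pt]
\sqrt N\,y_{i+1}/(y_ib) & \text{if } b\in[\,y_{i+2}/y_i,\ y_{i+1}^2/y_i^2\,].
\end{cases}
\]
Thus $c(N,\cdot)$ has an infinite staircase accumulating at $\beta_N$.
\end{corollary}

For $N\ge5$, the $\beta_N$ are the slopes of the irrational triangles whose Ehrhart functions were shown in \cite{cgls} to be quasipolynomials. So these staircases, like those of \cite{cgk}, occur together with period collapse.

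The proofs use exceptional classes. Error vectors and centers of obstructions come from \cite{ms}, the use of Cremona reduction from \cite{bp,cgfs}, and the role of the perimeter from \cite{cghmp}. The disjointness of steps in Proposition~\ref{prop:steps} follows the usual uniqueness argument for submaximal curves, compare \cite{dhkrs}, and Lemma~\ref{lem:add} is a packing stability statement in the spirit of \cite{biran}. The main new step is to turn the embedding problem into that of packing a thin pentagon by equal balls. An obstruction forces the pentagon to be narrow in one of three lattice directions, and each of these can be analyzed directly.

\section{Preliminaries}

\subsection{Blowups and Cremona moves}

If $x/y$ is a positive rational number, let $\w(x,y)$ list the side lengths of the squares obtained by cutting an $x\times y$ rectangle greedily. Let $\w(0,y)$ be empty. The squares of the entries of $\w(x,y)$ add up to $xy$. If there are any entries, they add up to $x+y$ minus the last one, and so to at least $\max(x,y)$.

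We write real divisor classes on a blowup of $\PP^1\times\PP^1$ as $[g,h;z_1,z_2,\dots]$, with
\[
[g,h;z]\cdot[g',h';z']=gh'+g'h-\sum z_iz_i',\qquad -K=[2,2;1,\dots,1].
\]
The fiber class $F=[0,1;0]$ has area $g$, and the exceptional divisor $E_i$ has area $z_i$. We call the $z_i$ {\em balls}, and we add balls of size zero whenever convenient. There are three kinds of {\em Cremona moves}: permuting the balls, {\em swapping} $g$ and $h$, and {\em flipping} $2r$ of the balls. A flip replaces each chosen $z_i$ by $g-z_i$ and adds $rg-\sum z_i$ to $h$, the sum being over the chosen balls. The moves preserve the product and $K$. The images of $E_1$ under sequences of moves are the {\em exceptional classes}, and the images of $F$ are the {\em conic classes}.

Let $\K$ be the set of classes with $g,h\ge0$ and nonnegative square that are nonnegative on every exceptional class. It is invariant under the moves. The balls of a class in $\K$ lie in $[0,g]$, since $E_i$ and $F-E_i$ are exceptional. In the usual basis for a blowup of $\PP^2$, the class $[g,h;z]$ is $(g+h-z_1;\,h-z_1,\,g-z_1,\,z_2,\dots)$. A vector $(d;d_1,d_2,\dots)$ is {\em reduced} if $d_1\ge d_2\ge\dots\ge0$ and $d\ge d_1+d_2+d_3$. We use the following known facts; see \cite[\S2]{cgfs} for an account of the first two.

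\begin{enumerate}
\item[(F1)] \cite{mcduff,hofer,concave,liliu} For rational $a,b\ge1$, we have $c(a,b)\le\lambda$ if and only if $\omega(\lambda):=[\lambda,\lambda b;\lambda\w(b,1),\w(a,1)]$ lies in $\K$.
\item[(F2)] \cite{bp,kk} A reduced vector of nonnegative square lies in $\K$. A class in $\K$ of positive square is equivalent under moves to a reduced vector.
\item[(F3)] \cite{nagata} On the blowup at very general points, every exceptional class is the class of a smooth rational curve. In particular, distinct exceptional classes meet nonnegatively.
\item[(F4)] (Riemann--Roch) On any blowup, an integral class $A$ with $A\cdot F\ge0$ has $h^0(A)\ge1+\frac12(A^2-K\cdot A)$.
\end{enumerate}

\subsection{Exceptional pairs}

Let $X$ be obtained from $\PP^1\times\PP^1$ by sufficiently many toric blowups over the points $(\infty,\infty)$ and $(0,0)$. Let $\Delta(k,l)$ be the triangle with vertices $(0,0)$, $(k,0)$, $(0,l)$. A {\em pair} $(D,M)$ consists of finite sums $D=\sum\Delta(k_i,l_i)$ and $M=\sum\Delta(p_i,q_i)$, with integers $k_i,l_i\ge0$ and $p_i,q_i\ge1$. It defines a class on $X$, additively in the summands. A summand $\Delta(k,l)$ of $D$ contributes $[l,k;\w(k,l)]$, and a summand $\Delta(p,q)$ of $M$ contributes $[0,0;\w(p,q)]$. The weights are placed at the points over $(\infty,\infty)$ and $(0,0)$, respectively, that are blown up to resolve the slope of the triangle.

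The classes of the primitive summands form the basis dual to the toric curves of $X$ other than the two coordinate axes. Hence the pairs are exactly the integral classes that are nonnegative on those curves. The product of two pairs is
\begin{equation}\label{eqn:product}
(D,M)\cdot(D',M')=\sum_{i,j}\max(k_il_j',k_j'l_i)-\sum_{i,j}\min(p_iq_j',p_j'q_i),
\end{equation}
which we abbreviate as $D\cdot D'-M\cdot M'$. Put
\begin{equation}\label{eqn:mu}
t=\sum\max(k_i,l_ib),\qquad s=\sum\min(p_i,q_ia),\qquad \mu_{(D,M)}(a,b)=s/t .
\end{equation}
The class $\omega(\lambda)$ is the real pair $(\lambda\Delta(b,1),\Delta(a,1))$, so $(D,M)\cdot\omega(\lambda)=\lambda t-s$. Comparing \eqref{eqn:product} and \eqref{eqn:mu} term by term gives
\begin{equation}\label{eqn:compare}
D\cdot D'\le tt'/b,\qquad M\cdot M'\ge ss'/a .
\end{equation}

An {\em exceptional pair} is a pair $C$ whose class is exceptional. It {\em obstructs} at $(a,b)$ if $\mu_C(a,b)>\sqrt{a/b}$, and the set of such points is its {\em step}. Since $M^2=D^2+1$, on the step we have
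\begin{equation}\label{eqn:error}
D^2\le t^2/b<s^2/a\le D^2+1 .
\end{equation}

\begin{proposition}\label{prop:steps}
Let $a,b\ge1$.
\begin{enumerate}
\item[(i)] $\mu_C(a,b)\le c(a,b)$ for every exceptional pair $C$.
\item[(ii)] $\mu_C(a,b)\,\mu_{C'}(a,b)\le a/b$ for distinct exceptional pairs $C,C'$.
\item[(iii)] If $c(a,b)>\sqrt{a/b}$, then exactly one exceptional pair $C$ obstructs at $(a,b)$, and $c(a,b)=\mu_C(a,b)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from (F1) and continuity, and (ii) from (F3) and \eqref{eqn:compare}.

For (iii), suppose first that $a$ and $b$ are rational. Take $\sqrt{a/b}\le\lambda<c(a,b)$ and put $\omega=\omega(\lambda)$. By (F1), some exceptional class is negative on $\omega$. Take $X$ large enough to carry it, and let $X'$ be the very general blowup with the same lattice. Let $\mathcal{A}$ be the set of integral classes with $A\cdot F\ge0$ and $A^2\ge K\cdot A$. These are effective on $X$ and on $X'$, by (F4). Among the $A\in\mathcal{A}$ with $A\cdot\omega<0$, choose one of least degree with respect to an ample divisor on $X$.

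Let $Z$ be a toric curve of $X$ other than an axis, or an exceptional class, and suppose that $A\cdot Z<0$. Then $A-Z$ is effective on $X$ or on $X'$, so $(A-Z)\cdot F\ge0$. By adjunction, $A-Z\in\mathcal{A}$. Its degree is smaller than that of $A$, so $(A-Z)\cdot\omega\ge0$, and hence $Z\cdot\omega<0$. This is impossible for the toric curves, so $A$ is a pair. If $Z$ is exceptional, then $Z\in\mathcal{A}$, and minimality gives $A=Z$.

The remaining possibility is that $A$ is nonnegative on all exceptional classes. Then moves that lower the nonnegative integer $d$ bring $A$ to a reduced vector $(d;d_1,d_2,\dots)$. If $K\cdot A\le0$, then
\[
\textstyle\sum d_i^2\le d_1^2+d_2^2+d_3(3d-d_1-d_2)\le d^2,
\]
and otherwise $A^2\ge K\cdot A>0$. So $A^2\ge0$, and the Hodge index theorem gives $A\cdot\omega\ge0$, a contradiction.

Thus some exceptional pair has $\mu_C>\lambda$. By (ii) it is unique and independent of $\lambda$, which proves (iii) at rational points. Near any point where $c>\sqrt{a/b}$, the inequalities \eqref{eqn:error} bound $t$ for the pairs that obstruct at rational points. Only finitely many pairs therefore occur, and (iii) follows by continuity.
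\end{proof}

The pair $(\Delta(1,0),\Delta(1,1))$ is exceptional, with $\mu=1$. Every other exceptional pair $C$ has $C\cdot F\ge1$, so $t\ge b$, while $s$ is bounded. Let $a_*\in\{1,9\}$, and suppose that $C$ obstructs somewhere in $\{a\ge a_*\}$. Then $\mu_C/\sqrt{a/b}$ attains its maximum over $\{a\ge a_*,\ b\ge1\}$. We call a point where it does so a {\em center}.

\begin{lemma}\label{lem:center}
A center is a rational point, say $(p/q,k/l)$ in lowest terms. If $q>1$ then $\Delta(p,q)$ is a summand of $M$, and if $l>1$ then $\Delta(k,l)$ is a summand of $D$.
\end{lemma}

\begin{proof}
Where $s$ is affine in $a$, the function $s/\sqrt a$ is strictly convex in $\log a$. So either $a=a_*$ or $s$ has a corner at $a$. Now suppose that $b>1$ and that $t=x+by$ near $b$, with integers $x,y$. As $t/\sqrt b$ has a local minimum, $x=by$. Then $t^2/b=4xy$ is an integer, so it equals $D^2$ by \eqref{eqn:error}. Equality in \eqref{eqn:compare} forces the summands of $D$ to have slope $b$, so $t$ has a corner at $b$ after all.
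\end{proof}

\subsection{An estimate for obstructive classes}

\begin{lemma}\label{lem:estimate}
Let $\omega=[g,h;z]$ satisfy $\omega^2=0$, $g>0$ and $0\le z_i\le g$. Let $C=[f,f';e]$ be an exceptional class with $C\cdot\omega<0$. Put $x_i=z_i/g$ and $\delta_i=e_i-fx_i$. Then $f\ge1$, $0\le e_i\le f$ and $\sum\delta_i^2<1$. Moreover, for any set $I$ of balls,
\begin{equation}\label{eqn:estimate}
f\Big(\sum_{i\in I}x_i(1-x_i)-2\Big)+1<\sqrt W,
\end{equation}
where $W$ is the sum of $(1-2x_i)^2$ over those $i\in I$ with $\delta_i(1-2x_i)<0$. If $I$ contains all the nonzero balls, the left side is $f\nu+1$, where $\nu=K\cdot\omega/g$.
\end{lemma}

\begin{proof}
The exceptional classes with $f=0$ are $E_i$ and $F-E_i$, and these are nonnegative on $\omega$. So $f\ge1$, and $0\le e_i\le f$ by (F3). From $\omega^2=0$ and $C^2=-1$ we get $2f\,C\cdot\omega=g(\sum\delta_i^2-1)$, so $\sum\delta_i^2<1$. Eliminating $f'$ from $C^2=K\cdot C=-1$ gives
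\[
\sum e_i(f-e_i)=2f^2-f-1 .
\]
Each term is nonnegative and equals $f^2x_i(1-x_i)+f\delta_i(1-2x_i)-\delta_i^2$. Keeping the terms in $I$, we find that the left side of \eqref{eqn:estimate} is less than $-\sum_I\delta_i(1-2x_i)$. Now apply Cauchy--Schwarz. The last claim follows from $\sum z_i^2=2gh$.
\end{proof}

\subsection{Adding small balls}

\begin{lemma}\label{lem:add}
Let $\omega_0\in\K$ have positive square, and suppose that it is at least $\frac32\eps$ on every conic class. Let $\omega$ be obtained by adding balls of size at most $\eps$, at least nine of which have size exactly $\eps$. If $\omega^2=0$, then $\omega\in\K$.
\end{lemma}

\begin{proof}
By (F2) we may take $\omega_0=(d;d_1,d_2,\dots)$ to be reduced. Put $g=d-d_1$ and $h=d-d_2$, so that $h\ge g\ge\frac32\eps$ and $\omega_0=[g,h;d-d_1-d_2,d_3,\dots]$.

If $g\le3\eps$, apply Lemma~\ref{lem:estimate} with $I$ a set of nine balls of size $\eps$. They have $x_i\in[\frac13,\frac23]$, so the left side of \eqref{eqn:estimate} is at least $1$ and $W\le1$. Hence no exceptional class is negative on $\omega$.

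If $g>3\eps$, then $\omega$ is reduced after reordering, unless its three largest entries $d_i$ are $d_1$, $d_2$ and a new ball $z>d-d_1-d_2$. In that case $z$ is the largest ball of $\omega=[g,h;\dots]$. Listing it first gives the reduced vector $(g+h-z;h-z,g-z,\dots)$. Either way (F2) applies.
\end{proof}

The {\em lattice width} of a polygon $P$ is the least length of the image of $P$ under a nonzero integral linear functional.

\begin{lemma}\label{lem:width}
Let $\omega_P$ be the nef class on $X$ defined by a convex polygon $P$. Then $\omega_P\in\K$, and $\omega_P$ is at least the lattice width of $P$ on every conic class.
\end{lemma}

\begin{proof}
Exceptional classes are effective on $X$ by (F4), which gives the first claim. A conic class has $h^0\ge2$, so it contains two distinct torus-invariant effective divisors. Their difference is the divisor of a character $\chi^u$, so one of them contains the divisor of zeros of $\chi^u$. The $\omega_P$-area of the latter is the length of the image of $P$ under $\det(u,\cdot)$.
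\end{proof}

\section{The obstructions}

\subsection{The four families}

Each function in $\cL$ is written in the form \eqref{eqn:mu}, and so it names a pair. Here the constant $j$ in a denominator stands for $\Delta(j,0)$, the constant $1$ in a numerator stands for $\Delta(1,1)$, and a term $\min(a,0)$ is omitted.

\begin{lemma}
The pairs in $\cL$ are exceptional.
\end{lemma}

\begin{proof}
The class of $L_{m,j}$ is $[1,m+j;1^{\times(2m+2j+1)}]$. Flipping all balls but one gives $[1,0;1]$, which is exceptional. The same flip, after a swap, shows that $Z_d=[d,1;1^{\times(2d+1)}]$ is exceptional.

For $A_m$, flipping the $m$ balls of $D$ and the $m+4$ balls of $M$ gives $Z_{d+1}$. For $H_m$, flip the first $m$ balls of $D$ and the first $m+2$ balls of $M$. According as $m=2d-1$ or $m=2d$, this gives
\[
[2d+1,d;\,d^{\times4},1^{\times(2d+1)}]\quad\text{or}\quad[2d+2,d+1;\,(d+1)^{\times3},d,1^{\times(2d+2)}].
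\]
Swapping and then flipping the first four balls gives $Z_d$ or $Z_{d+1}$.

We have $S_{N,1}=L_{N-1,0}$ and $S_{N,2}=L_{N-2,0}$. For $i\ge3$ put $(k,l,k')=(u_{i+2},u_i,u_{i-2})$, so that $k=(N-2)l-k'$ and $0<k'<l$. The class of $S_{N,i}$ is $[l,k;\w(k,l),e_1,\dots,e_N]$, where the $e_j$ differ by at most one and add up to $k+l$. Flipping the $e_j$ and the first $N-2$ balls of $\w(k,l)$ gives
\[
[l,k';\,\w(l,k'),\,l-e_1,\dots,l-e_N].
\]
The numbers $l-e_j$ differ by at most one and add up to $l+k'$. After a swap this is the class of $S_{N,i-2}$, and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stairs}]
We have $S_{N,i}(N,b)=\sqrt N\,y_{i+1}/\max(y_ib,y_{i+2})$. This exceeds $\sqrt{N/b}$ exactly when $y_{i+2}^2/y_{i+1}^2<b<y_{i+1}^2/y_i^2$, and this interval is nonempty because $y_{i+1}^2-y_iy_{i+2}=1$. Now use Proposition~\ref{prop:steps} and continuity.
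\end{proof}

\begin{lemma}\label{lem:gaps}
Suppose that an exceptional pair not in $\cL$ obstructs at $(a,b)$. Put $\lambda=\sqrt{a/b}$ and $n=\lfloor b\rfloor$. Then $\mu(a,b)<\lambda$ for all $\mu\in\cL$, and:
\begin{enumerate}
\item[(i)] $a>n+2$, $\lambda b>n+1$ and $\lambda>\frac{n+2}{n+1}$.
\item[(ii)] If $b=n$, then $a>n+3$ and $\lambda>\frac{n+3}{n+1}$.
\item[(iii)] If $a=N$ is an integer, then $b<(N-2)^2/N\le N-3$.
\item[(iv)] $(a,b)$ is not $(m+4,m)$ or $(m+\frac52,m+\frac12)$ for any integer $m\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is Proposition~\ref{prop:steps}(ii). In particular $\lambda>1$, so $a/b>\lambda$. Then $L_{n,0}<\lambda$ forces $\lambda b>n+1$, that is, $a/(n+1)>\lambda$. Now $L_{n+1,0}<\lambda$ gives the rest of (i), and $L_{n,1}<\lambda$ gives (ii).

In (iii) we have $N\ge4$ and $b<N$ by (i). The functions $S_{N,i}$ exclude $\beta_N<b\le N$. The function $L_{N-3,1}=N/(\max(b,N-3)+1)$ is at least $\sqrt{N/b}$ for $(N-2)^2/N\le b\le\beta_N$.

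For (iv), the quantity $s^2/a-t^2/b$ for $A_m$ at $(m+4,m)$ is $1$ for odd $m$ and $\frac1{m+4}$ for even $m$. For $H_m$ at $(m+\frac52,m+\frac12)$ it is $\frac12$. So these pairs obstruct at those points.
\end{proof}

\subsection{The three staircases}

\begin{lemma}\label{lem:old}
Let $b_*\in\{1,2,\frac32\}$. If an exceptional pair $C$ obstructs at a point $(a,b_*)$ with $b_*\le a\le\phi$, then on the whole step of $C$ the function $\mu_C$ agrees with a member of $\mathcal{R}$.
\end{lemma}

\begin{proof}
Write $b_*=k/l$. By Theorem~\ref{thm:cgk}, $a$ lies in some interval $(a_i,a_{i+1})$, on all of which $c(\cdot,b_*)$ exceeds the volume bound. Steps are open and disjoint, so $C=(D,M)$ obstructs on the whole interval. Therefore $s$ is proportional to $a$ just left of $b_i$, and constant just right of $b_i$.

By \cite[\S4--5]{cgk}, the numbers $r_i$ and $r_{i+2}$ are coprime. Also $kr_ir_{i+2}=lr_{i+1}^2+1$ for odd $i$, and $lr_ir_{i+2}=kr_{i+1}^2+1$ for even $i$. Hence $M=\gamma\Delta(r_{i+2},r_i)$ for an integer $\gamma$, and at $(b_i,b_*)$ we have
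\[
s^2/a-t^2/b=\gamma^2r_ir_{i+2}(1-b_i/a_{i+1})\in\{\gamma^2/k,\ \gamma^2/l\}.
\]
So $\gamma=1$ by \eqref{eqn:error}. There are then $f_i$ lattice points of the quadrant strictly below the hypotenuse of $M$. Since $C^2=K\cdot C$, Pick's formula shows that the Minkowski sum $D$ contains $f_i+1$ lattice points. Consequently $c_{f_i}(E(1,a))\ge s$ and $c_{f_i}(E(1,b))\le t$ for all $a,b$. The ratio of these capacities lies between $\mu_C$ and $c$, which agree on the step.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

By Proposition~\ref{prop:steps} and Lemma~\ref{lem:gaps}(i), it suffices to show that an exceptional pair $C$ not in $\cL$ cannot obstruct at a point with $a\ge9$. Suppose that it does, and let $(a,b)$ be a center for $a_*=9$. Put
\[
\lambda=\sqrt{a/b},\quad \eps=\lambda-1>0,\quad n=\lfloor b\rfloor,\quad N=\lfloor a\rfloor\ge9,\quad\alpha=a-N .
\]
Then $\omega=\omega(\lambda)$ has $\omega^2=0$ and $C\cdot\omega<0$. The triangle $\lambda\Delta(b,1)$ has lattice width $\lambda$, and $\w(a,1)$ begins with nine balls of size $1$. So Lemmas~\ref{lem:add} and \ref{lem:width} give $\lambda<\frac32$. We reach a contradiction in six steps.

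\medskip
{\em Step 1.} We first pass to a pentagon. Choose $m_0\in\{n,n+1\}$ with $N=m_0+2j$ for an integer $j$. By Lemma~\ref{lem:gaps}(i), $j\ge1$. Put $\xi=|b-m_0|$. Flipping the first $m_0$ balls of $\lambda\w(b,1)$ and the first $N$ balls of $\w(a,1)$ turns $\omega$ into
\begin{equation}\label{eqn:first}
[\lambda,g_0;\ \lambda\w(\xi,1),\ \w(\alpha,1),\ \eps^{\times N}],\qquad g_0=\lambda(\max(b,m_0)+j)-N .
\end{equation}
The numbers
\[
v=g_0-\alpha=\lambda(\max(b,m_0)+j)-a,\qquad w=g_0-\lambda\xi=\lambda(\min(b,m_0)+j)-N
\]
are positive. For $v$ this is the inequality $L_{m_0,j}<\lambda$. For $w$ it is $L_{n+1,j-1}<\lambda$ if $m_0=n$, and $L_{n,j}<\lambda$ if $m_0=n+1$. Note that
\begin{equation}\label{eqn:Neps}
N\eps=\lambda j'+w,\qquad\text{where } j'=j \text{ if } m_0=n,\text{ and } j'=j+\xi\text{ otherwise.}
\end{equation}

Deleting the balls $\eps^{\times N}$ from \eqref{eqn:first} leaves the class $\omega_P$ of the convex polygon $P$ with vertices
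\[
(\alpha,0),\quad(g_0,0),\quad(w,\lambda),\quad(0,\lambda),\quad(0,1).
\]
Its area is $N\eps^2/2$. By Lemmas~\ref{lem:add} and \ref{lem:width}, $P$ has width less than $\frac32\eps$ for some primitive functional $dx+d'y$ with $d\ge0$.

We cannot have $d=0$, since $\lambda>\frac32\eps$. For $d\ge1$ the width is at least $d\cdot\operatorname{area}(P)/\lambda\ge d\eps/2$, by \eqref{eqn:Neps}. So $d\le2$. For $r=d'/d\in[0,1]$ the width is
\[
d\big(\max(g_0,w+r\lambda)-\min(\alpha,r)\big).
\]
For $r\notin[0,1]$ it is at least $d$ times the width for $x$ or for $x+y$. Hence $P$ has width $g<\frac32\eps$ for one of the functionals $x$, $x+y$, $2x+y$.

In each case we will bring $\omega$ to a form $[g,\cdot\,;\dots]$ by moves that do not involve the balls $\eps^{\times N}$. Since $\omega_P\in\K$, all the other balls then lie in $[0,g]$.

\medskip
{\em Step 2.} Consider the functionals $x$ and $x+y$. For $x$ we have $g=g_0$. We swap, and set $m=m_0$ and $N'=N$. For $x+y$ we have $g=w+\lambda-\alpha$. We flip the balls $\lambda\xi$ and $\alpha$ and then swap. We let $m$ be the element of $\{n,n+1\}$ other than $m_0$, and set $N'=N+1$.

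In both cases $N'=m+2i$ with $i\ge1$. Put
\[
\zeta_1=\lambda|b-m|,\quad\zeta_2=|a-N'|,\quad\zeta_1^+=\lambda\max(b-m,0),\quad\zeta_2^-=\max(N'-a,0).
\]
Then $\omega$ has become
\begin{equation}\label{eqn:second}
[g,\lambda;\ \eps^{\times N},\ \eps+\zeta_2,\ \w(\zeta_1,\lambda),\ \w(\zeta_2,1-\zeta_2^-)],
\end{equation}
where the ball $\eps+\zeta_2$ is present only if $N'=N+1$, and
\begin{equation}\label{eqn:g}
g=N'\eps-i\lambda+\zeta_1^++\zeta_2^- .
\end{equation}
We call the last two sequences in \eqref{eqn:second} the {\em tails}, and we let $gB$ be the sum of their entries. By \eqref{eqn:g}, the number $\nu=K\cdot\omega/g$ is given by
\begin{equation}\label{eqn:nu}
g\nu=gB-g-\zeta_1^+-(2-i)\lambda .
\end{equation}

The equation $\omega^2=0$ reads $2\lambda g=N'\eps^2+2\eps\zeta_2^-+\lambda\zeta_1+\zeta_2$. Substituting for $N'\eps$ from \eqref{eqn:g}, we obtain
\begin{equation}\label{eqn:vol}
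\zeta_1+\zeta_2\le(\lambda+1)g-i\lambda\eps .
\end{equation}
Since $g<\frac32\eps$, this forces $i\le2$. We call $i=1$ {\em Case 1} and $i=2$ {\em Case 2}.

In Case 1 we have $g-\eps=\lambda\max(b,m)-(m+1)+\zeta_2^-$, which is positive because $L_{m,0}<\lambda$. Also $8\eps\le1+g$ by \eqref{eqn:g}, so $\eps<\frac2{13}$ and $g<\frac3{13}$. In Case 2, the right side of \eqref{eqn:vol} is $2(g-\eps)+\eps(g-2\eps)$, so
\begin{equation}\label{eqn:small}
0\le\zeta_1+\zeta_2\le2(g-\eps)<\eps .
\end{equation}

\medskip
{\em Step 3.} Now consider the functional $2x+y$, which we call {\em Case 3}. Here we put $\zeta_1=\lambda|2\xi-1|$ and $\zeta_2=|2\alpha-1|$. We write $\zeta_1^\pm$ and $\zeta_2^\pm$ for the positive and negative parts of $\lambda(2\xi-1)$ and $2\alpha-1$. The width is
\begin{equation}\label{eqn:half}
g=2v+\zeta_1^-+\zeta_2^+=2w+\eps+\zeta_1^++\zeta_2^- ,
\end{equation}
so $v<\frac34\eps$ and $w<\frac14\eps$. Twice the area of $P$ is $v+w(1+2\eps)+\lambda\xi\eps=N\eps^2$. By \eqref{eqn:Neps}, this says that
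\[
v+\lambda w=\lambda\eps(j'-\xi).
\]
The left side is less than $\lambda\eps$, so $j=1$ and $m_0=n$. Thus $b=n+\xi$, $N=n+2$ and $(N-1)\eps=1+w$. In particular $\eps<\frac4{31}$. Eliminating $v$ and $w$ with \eqref{eqn:half} gives
\[
(\lambda+1)g-2\lambda\eps=\zeta_1^++\lambda\zeta_1^-+\zeta_2^++\lambda\zeta_2^- .
\]
So \eqref{eqn:small} holds in this case too.

In \eqref{eqn:first} we now swap, flip the first two balls of each of $\lambda\w(\xi,1)$ and $\w(\alpha,1)$, and swap again. The result is
\[
\big[g,g_0;\ \eps^{\times N},\ \text{four balls},\ \w(\zeta_1,\tfrac{\lambda-\zeta_1}2),\ \w(\zeta_2,\tfrac{1-\zeta_2}2)\big].
\]
Again we call the last two sequences the tails, and let $gB$ be the sum of their entries. The four balls add up to $g+2g_0-\lambda$ and $N\eps=\lambda+w$, so
\begin{equation}\label{eqn:nu3}
\nu=B-1+w/g .
\end{equation}

\medskip
{\em Step 4.} In all three cases $\eta:=\eps/g$ lies in $(\frac23,1]$, so Lemma~\ref{lem:estimate} applies. Write $C=[f,f';e]$ in the new coordinates.

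In Case 1 both tails are nonempty. Indeed, $\zeta_1=0$ would give $b=m$ and $a<m+3$, while $\zeta_2=0$ would give $a=m+2$ and $b\ge a-3$. These contradict Lemma~\ref{lem:gaps}(ii) and (iii). In Cases 2 and 3 at least one tail is nonempty, by Lemma~\ref{lem:gaps}(iv).

We claim that $e_\iota\ge1$ for every ball $\iota$ of a tail. If the first tail is nonempty, then $b=k/l$ is not an integer, because $\zeta_1<\lambda$. So $\Delta(k,l)$ is a summand of $D$, by Lemma~\ref{lem:center}. In the original coordinates, a ball of this tail is the area of $E_\iota$ or of $F-E_\iota$, for a point over $(\infty,\infty)$. Every summand of $C$ is nonnegative on that class, and $\Delta(k,l)$ gives $l/\lambda$ times the size of the ball. This proves the claim for the first tail. The same argument with $M$ proves it for the second.

\medskip
{\em Step 5.} Suppose that $f=1$. Then each ball $\eps$ has $|\delta_\iota|\ge1-\eta$, and each ball $z$ of a tail has $\delta_\iota=1-z/g$.

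In Case 1, each tail begins with at least three equal balls $\zeta_1$ or $\zeta_2$, since $\zeta_1,\zeta_2\le g<\frac14$. By \eqref{eqn:vol},
\[
(1-\eta)+(1-\zeta_1/g)+(1-\zeta_2/g)\ge1-\eps(1-\eta)>\tfrac{37}{39}.
\]
Cauchy--Schwarz then gives $\sum\delta_\iota^2\ge(\frac{37}{39})^2/(\frac19+\frac13+\frac13)>1$.

In Cases 2 and 3, a nonempty tail has at least two balls, and each has size at most $2(g-\eps)$ by \eqref{eqn:small}. So
\[
\textstyle\sum\delta_\iota^2\ge9(1-\eta)^2+2(2\eta-1)^2\ge\frac{18}{17}.
\]
Both bounds contradict Lemma~\ref{lem:estimate}.

\medskip
{\em Step 6.} Suppose finally that $f\ge2$. Put $R=2\nu+1$. Let $\kappa=1$ in Cases 1 and 2, and $\kappa=4$ in Case 3. We claim that
\begin{equation}\label{eqn:claim}
R\ge(N-2)\eta-2\qquad\text{and}\qquad B+\kappa\le\tfrac{16}{25}R^2 .
\end{equation}

In Case 1 we have $gB\ge\lambda+1-\zeta_2^-$. So \eqref{eqn:g} and \eqref{eqn:nu} give $\nu\ge(N'-1)\eta-2>\frac{10}3$. This implies the first inequality, and also $R>\frac{23}3$. Moreover $\lambda/g\le N'\eta+1\le\nu+4$ by \eqref{eqn:g}. Hence $B\le2\nu+6=R+5$ by \eqref{eqn:nu}, which implies the second inequality.

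In Case 2 we have $g(R+1)=2gB-2\zeta_1^+$. If $\zeta_1>0$, this is at least
\[
2\lambda-2\zeta_1^+=N'\eps-g-\zeta_1^++\zeta_2^- .
\]
If $\zeta_1=0$, it is at least $2-2\zeta_2^-=(N'-2)\eps-g-\zeta_2^-$. By \eqref{eqn:small}, both are at least $(N-2)\eps-g$. This gives the first inequality, and so $R>\frac83$. The second follows from $B=\nu+1+\zeta_1^+/g\le\frac R2+\frac76$.

In Case 3 we have $gB\ge\frac12(1-\eps)$ and $1>(N-\frac54)\eps$. So \eqref{eqn:nu3} gives $R\ge(N-\frac94)\eta-1\ge\frac72$ and $B\le\frac12(R+1)$. Both inequalities follow, and the claim is proved.

We now bound $W$ in Lemma~\ref{lem:estimate}, taking $I$ to be all the balls displayed above. The quotient $\sqrt N(2\eta-1)/((N-2)\eta-2)$ increases with $\eta$, and at $\eta=1$ it is $\sqrt N/(N-4)\le\frac35$. So the balls $\eps^{\times N}$ contribute at most $\frac9{25}R^2$. The other balls outside the tails contribute at most $\kappa$.

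A ball of a tail, with normalized size $x$, contributes only if $x>1/f$, because $e_\iota\ge1$ and $f\ge2$. It then contributes $(1-2x)^2\le(f-1)x$. Altogether, by \eqref{eqn:claim},
\[
W\le\tfrac9{25}R^2+\kappa+(f-1)B\le R^2+(f-2)B .
\]
Since $B\le\frac{16}{25}R^2-1\le R(R-1)=2R\nu$, we get
\[
W\le\big(R+(f-2)\nu\big)^2=(f\nu+1)^2 .
\]
This contradicts \eqref{eqn:estimate} and completes the proof of Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem~\ref{thm:all}}

Let $\mathcal{F}$ consist of the functions of those exceptional pairs that have a nonempty step, are not in $\cL$, and are not covered by Lemma~\ref{lem:old}. The formula for $c$ then holds by Proposition~\ref{prop:steps}, since every member of $\mathcal{R}$ is at most $c$. Distinct pairs have distinct centers, so it remains to bound the denominators of a center.

Let $C$ be such a pair, and let $(a,b)=(p/q,k/l)$ be a center for $a_*=1$, in lowest terms. By the previous section and Lemma~\ref{lem:gaps}, we have $n+2<a<9$, where $n=\lfloor b\rfloor$. The exceptional class $(3;2,1^{\times6})$ is a pair with function $G=(\min(a,7)+1)/(3b)$ and center $(7,1)$. We may assume that $C$ is not this pair, so that $G<\lambda=\sqrt{a/b}$.

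We will apply Lemma~\ref{lem:estimate} directly to $\omega(\lambda)$. Here
\begin{equation}\label{eqn:J}
\nu=\frac{K\cdot\omega(\lambda)}{\lambda}=J-\frac1l-\frac1{\lambda q},\qquad J=(\lambda-1)\Big(b-\frac1\lambda\Big).
\end{equation}
The function $J$ increases with $\lambda$ and with $b$. By Lemma~\ref{lem:gaps}(i),
\begin{equation}\label{eqn:Jbound}
J>\frac1{n+1}\Big(b-\frac{n+1}{n+2}\Big).
\end{equation}
This gives $J>\frac{11}{20}$ if $n\ge3$, $J>\frac5{12}$ if $n=2$, and $J>\frac13$ if $\frac43\le b<2$. For $b\le\frac43$, the inequality $\lambda>2/b$ gives $J>1-\frac b2\ge\frac13$.

\medskip
{\em Step 1.} We show that $J-\frac1l\ge\frac1{24}$. The bounds above prove this for $l\ge4$, for $l=3$ with $n\ge2$, and for $l=2$ with $n\ge3$. For $b=\frac53$ and $b=\frac52$, the inequality \eqref{eqn:Jbound} gives $J>\frac12$ and $J>\frac7{12}$. For an integer $b\ge3$, Lemma~\ref{lem:gaps}(ii) gives $J>\frac76$.

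Four values of $b$ remain. For $b=1,2,\frac32$ we have $a>\phi$ by the choice of $C$, and for $b=\frac43$ we have $a>3$. In each row of the following table, the function shown is less than $\lambda$ at $(a,b)$, but it is at least the volume bound on the interval shown. So $a$ lies to the right of that interval, and the last two columns follow.
\[
\begin{array}{c|l|c|c|c}
b&\text{function}&\text{interval}&\lambda>&J-\frac1l>\\ \hline
1&G=(\min(a,7)+1)/3&[\phi,7]&8/3&1/24\\
2&A_2=(\min(a,6)+1)/4&[\phi,6]&7/4&1/14\\
3/2&S_{4,4}=(\min(a,4)+1)/3&[\phi,4]&5/3&1/10\\
4/3&S_{4,6}=(\min(a,4)+3)/4&[3,4]&7/4&5/21
\end{array}
\]

\medskip
{\em Step 2.} We show that $J-\frac1{\lambda q}\ge\frac1{24}$. If $q\ge2$ and $n\ge2$, then Lemma~\ref{lem:gaps}(i) bounds the left side below by $\frac{n^2-3}{2(n+1)(n+2)}\ge\frac1{24}$. If $n=1$, then $\lambda>\frac32$ and $\lambda b>2$. For $q\ge3$ we therefore get the lower bound $\frac13-\frac29$.

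Suppose that $n=1$ and $q=2$, so that $a\ge\frac72$. We use $\lambda J=(\lambda-1)(\lambda b-1)$. If $\lambda\ge\frac85$, the left side is at least $1-\frac3{2\lambda}\ge\frac1{16}$. Otherwise $\lambda b=a/\lambda>\frac{35}{16}$, so $\lambda J>\frac{19}{32}$, and the left side is at least $\frac{15}{256}$.

Finally suppose that $q=1$ and $a=N$. By Lemma~\ref{lem:gaps}(iii) we have $1\le b<(N-2)^2/N$, so $N\ge5$. The left side is $\sqrt{Nb}-b-1$, which is concave in $b$. Its values at the two endpoints are $\sqrt N-2$ and $(N-4)/N$, and both are at least $\frac15$.

\medskip
{\em Step 3.} Let $Q=\max(l,q)$. Steps 1 and 2, with \eqref{eqn:J}, give $\nu\ge\frac1{24}-\frac1Q$. By Lemma~\ref{lem:center}, the class $C=[f,f';e]$ has $f\ge l$ and $f\ge\max e_i\ge q$. The number of balls of $\omega(\lambda)$ is at most $n+l+\lfloor a\rfloor+q\le14+2Q$. So if $Q\ge24$, then \eqref{eqn:estimate} gives
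\[
\frac Q{24}\le f\nu+1<\sqrt{14+2Q}.
\]
Hence $Q<1200$, which proves Theorem~\ref{thm:all}. \qed

\end{document}
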